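\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Transport under the weak MTW condition]{Optimal transport under the weak Ma--Trudinger--Wang condition: global regularity and non-convex targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove global regularity of optimal maps between $c$-convex domains for every nondegenerate twisted $C^4$ cost satisfying the weak Ma--Trudinger--Wang condition. The potential is $C^{1,1-\varepsilon}$ and $W^{2,p}$ for continuous densities, and $C^{2,\alpha}$ up to the boundary for $C^\alpha$ densities and $C^{1,\alpha}$ domains. No uniform convexity is assumed. For smooth data and a piecewise smooth target that is a finite union of $c$-convex sets, the singular set is a smooth hypersurface outside a closed set of dimension at most $n-2$. Both results come from a monotonicity formula involving only first derivatives of the potentials.
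\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the regularity of optimal transport for general costs, with convex and with non-convex targets. Let $X,Y\subset\R^n$, $n\ge2$, be closures of bounded domains. Let $c$ be of class $C^4$ near $X\times Y$, and put $b=-c$. We assume throughout the following conditions.
\begin{enumerate}
\item[(A1)] On $X\times Y$ we have $\det b_{xy}\ne0$, and the maps $y\mapsto b_x(x,y)$ and $x\mapsto b_y(x,y)$ are injective.
\item[(A2)] The sets $b_x(x,Y)$ and $b_y(X,y)$ are convex for all $x\in X$, $y\in Y$.
\item[(A3w)] If $y(x,p)$ is defined by $b_x(x,y)=p$ and $\mathcal A(x,p)=b_{xx}(x,y(x,p))$, then
\[
D^2_{p_kp_l}\mathcal A_{ij}\,\xi_i\xi_j\zeta_k\zeta_l\ge0\qquad\text{whenever }\xi\cdot\zeta=0 .
\]
\end{enumerate}
The last is the weak Ma--Trudinger--Wang condition. Its strict form is called (A3s). A set $\mathcal C\subset Y$ is $c$-convex if $b_x(x,\mathcal C)$ is convex for every $x\in X$.

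Let $\Omega\subset X$ and $\Omega^*\subset Y$ be open sets carrying densities $f$ and $g$ of equal mass, both bounded between positive constants. There is a unique optimal map $T$ from $f\,dx$ to $g\,dy$, and it is given by a semiconvex potential $u$ through
\[
Du(x)=b_x(x,T(x))\qquad\text{for a.e. }x\in\Omega;
\]
see \cite[Chapter~10]{V}. Let $\Sigma$ be the closure in $\Omega$ of the set where $u$ is not differentiable.

For the quadratic cost and convex domains, global regularity goes back to Caffarelli~\cite{C92,C96}. Chen--Liu--Wang~\cite{CLW} removed uniform convexity from the $C^{2,\alpha}$ estimate, and Savin--Yu~\cite{SY} proved $W^{2,p}$ estimates on arbitrary planar convex domains. Collins--Tong~\cite{CT} discovered a monotonicity formula which gives $C^{1,1-\varepsilon}$ and $W^{2,p}$ estimates on all convex domains for Dini densities, and $C^{2,\alpha}$ estimates on $C^{1,\alpha}$ convex domains. Chen--Li--Wang extended the $W^{2,p}$ estimate to continuous densities; see the account in \cite{P}.

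For general costs, Ma--Trudinger--Wang~\cite{MTW} proved interior smoothness under (A3s) and showed that $c$-convexity of the target is necessary. Loeper~\cite{L} showed that (A3w) is necessary. Under (A3s), interior $C^{2,\alpha}$ estimates for H\"older densities are due to Liu--Trudinger--Wang~\cite{LTW}, and boundary $C^{2,\gamma}$ regularity was recently obtained by Hong--Wang~\cite{HW} using a monotonicity formula. Under (A3w), Trudinger--Wang~\cite{TW} proved global smoothness for smooth data on uniformly $c$-convex domains. Liu--Trudinger~\cite{LT} proved Pogorelov estimates, and Figalli--Kim--McCann~\cite{FKM} and Guillen--Kitagawa~\cite{GK} proved interior $C^{1,\beta}$ regularity for bounded densities.

The first theorem establishes the full theory under the two necessary conditions.

\begin{theorem}\label{global}
Assume \emph{(A1), (A2), (A3w)}, and let $\Omega=\inter X$, $\Omega^*=\inter Y$.
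\begin{enumerate}
\item[(i)] The map $T$ extends to a homeomorphism of $\overline\Omega$ onto $\overline{\Omega^*}$.
\item[(ii)] If $f\in C(\overline\Omega)$ and $g\in C(\overline{\Omega^*})$, then $T$ and $T^{-1}$ are H\"older continuous up to the boundary with every exponent less than one, and $u\in W^{2,p}(\Omega)$ for every $p<\infty$.
\item[(iii)] If $f\in C^\alpha(\overline\Omega)$ and $g\in C^\alpha(\overline{\Omega^*})$, $0<\alpha<1$, then $u\in C^{2,\alpha}_{\rm loc}(\Omega)$. If also $\partial\Omega,\partial\Omega^*\in C^{1,\alpha}$, then $u\in C^{2,\alpha}(\overline\Omega)$.
\item[(iv)] If the cost, the boundaries and the densities are smooth, then $T$ is a smooth diffeomorphism of $\overline\Omega$ onto $\overline{\Omega^*}$.
\end{enumerate}
\end{theorem}

To our knowledge, even the interior parts of (ii) and (iii) were not known under (A3w).

When the target is not $c$-convex, $T$ may jump. The singular set is negligible by Figalli--Kim~\cite{FK} and De Philippis--Figalli~\cite{DF}. For the quadratic cost, Chen--Li--Li--Liu--Wu proved that it has dimension at most $n-1$ for smooth domains~\cite{P2}. For polyhedral targets they proved in \cite{P} that $\Sigma$ is a smooth hypersurface outside a set of dimension at most $n-2$, as conjectured in \cite{CLL}. The second theorem extends this structure to all costs satisfying (A3w) and to curved targets.

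\begin{theorem}\label{singular}
Assume \emph{(A1), (A2), (A3w)} with $c$ smooth. Let $\Omega\subset X$ be any open set, and let $\Omega^*$ be the interior of a finite union of compact $c$-convex sets with nonempty interior. Suppose that $\Omega^*$ is a smooth domain near every boundary point outside a closed set $Z\subset\partial\Omega^*$ with $\dim_\HH Z\le n-2$. Let $f\in C^\infty(\Omega)$ and $g\in C^\infty(\overline{\Omega^*})$.

Then $u$ is smooth in $\Omega\setminus\Sigma$, and there is a relatively closed set $E\subset\Sigma$ with $\dim_\HH E\le n-2$ such that $\Sigma$ is a smooth hypersurface near each point of $\Sigma\setminus E$.
\end{theorem}

\begin{remark}
For the quadratic cost, with $X,Y$ large balls and $Z$ the skeleton of a polyhedron, this is \cite[Theorem~1.1]{P}. Finite unions of balls in general position are also covered. Arbitrary smooth targets are not: the proof needs the target to be locally star-shaped, which fails on a concave face. We do not settle the codimension two statement in that case.
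\end{remark}

The main tool is easiest to see for $c=-x\cdot y$, constant densities and convex domains. Let $v$ be the dual potential, normalized so that $u,v\ge0$ and both vanish at the origin. On the graph of $T$,
\[
x\cdot Du=u+v=y\cdot Dv .
\]
Let $\omega$ be convex and decreasing, and let $G(h)=\int\omega(u/h)\,dx+\int\omega(v/h)\,dy$. One integration by parts in each domain gives
\[
2hG'(h)+\frac1h\int(v-u)\bigl(\omega'(v/h)-\omega'(u/h)\bigr)\le nG(h).
\]
The integrand is nonnegative, and for strictly convex $\omega$ it vanishes exactly where $x\cdot Du=2u$. This is a first order counterpart of \cite[Theorem~3.1]{CT}. It contains no Hessian, so it holds for weak solutions without approximation. It also uses only the \emph{inequalities} $x\cdot Du\ge u+v$ and $y\cdot Dv\ge u+v$. In $c$-exponential coordinates, (A3w) supplies these up to a factor close to one, however eccentric the sections are.

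Several other ideas come from \cite{P}: the choice of a dominant piece and of a support point in the proof of strict convexity, the localization at an end of a subdifferential, and the use of H\"older estimates to bound dimensions. The counting of good and bad scales is credited there to Chen--Li--Wang.

Section~\ref{prelim} collects the consequences of (A3w). Section~\ref{convexity} proves strict convexity up to the boundary, and Section~\ref{mono} proves the monotonicity formula and the $C^{1,1-\varepsilon}$ estimate. Theorems~\ref{global} and~\ref{singular} are proved in Sections~\ref{globalsec} and~\ref{singsec}. Appendix~\ref{flat} contains the perturbation argument near a flat boundary.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
Throughout, $\overline{\Omega^*}=\mathcal C_1\cup\dots\cup\mathcal C_N$, where the $\mathcal C_j$ are compact $c$-convex sets with nonempty interior. In Theorem~\ref{global}, $N=1$. Unless stated otherwise, constants $C,c_0,c_1,\dots$ depend only on $n$, the cost, $X$, $Y$ and the bounds for the densities.

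We extend the Kantorovich potentials so that
\[
u(x)=\max_{y\in\overline{\Omega^*}}\{b(x,y)-v(y)\}\ \text{ on }X,\qquad
v(y)=\max_{x\in X}\{b(x,y)-u(x)\}\ \text{ on }Y .
\]
The optimal plan $\gamma$ is supported in the compact set
\[
\Gamma=\{(x,y)\in X\times\overline{\Omega^*}:u(x)+v(y)=b(x,y)\}.
\]
Write $\Gamma(x)=\{y:(x,y)\in\Gamma\}$ and $K(y)=\{x:(x,y)\in\Gamma\}$. For $\gamma$-almost every $(x,y)$ we have $Du(x)=b_x(x,y)$ and $Dv(y)=b_y(x,y)$. For $x\in\Omega$, $\partial u(x)=\co b_x(x,\Gamma(x))$.

For $(x_0,y_0)\in\Gamma$ define the nonnegative functions
\[
u_{y_0}=u-b(\cdot,y_0)+v(y_0),\qquad v_{x_0}=v-b(x_0,\cdot)+u(x_0),
\]
and the sections
\[
S_h(y_0)=\{x\in X:u_{y_0}<h\},\qquad S^*_h(x_0)=\{y\in\overline{\Omega^*}:v_{x_0}<h\}.
\]
Put $\Psi(x,y)=b(x,y)-b(x,y_0)-b(x_0,y)+b(x_0,y_0)$. Then $|\Psi|\le C|x-x_0||y-y_0|$, and
\begin{equation}\label{dual}
u_{y_0}(x)+v_{x_0}(y)\ge\Psi(x,y)\ \text{ on }X\times Y,\quad\text{with equality on }\Gamma .
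\end{equation}

We call $b_y(\cdot,y_0)$ the \emph{$y_0$-coordinates} on $X$, and $b_x(x_0,\cdot)$ the \emph{$x_0$-coordinates} on $Y$. They make $X$, $Y$ and the $\mathcal C_j$ convex, and they distort distances and volumes by bounded factors. After an affine change in each, the base pair $(x_0,y_0)$ is the origin and $\Psi_{xy}(0,0)=I$. We then speak of \emph{adapted coordinates}. In them $\Psi$ has bounded $C^3$ norm and
\begin{equation}\label{taylor}
\Psi(x,y)=x\cdot y+O\bigl(|x||y|(|x|+|y|)\bigr).
\end{equation}

\subsection{Basic estimates}
Condition (A3w) is symmetric in the two variables \cite{MTW,KM}. It is used only through the next lemma and its symmetric version. The lemma is a known quantitative form of Loeper's maximum principle; compare \cite{KM,FKM,GK}.

\begin{lemma}\label{almostconvex}
Let $x_s$, $0\le s\le1$, be a segment in $y_0$-coordinates, let $y\in Y$, and put $\varphi(s)=b(x_s,y)-b(x_s,y_0)$. Then $\varphi''\ge-\kappa|\varphi'|$ with $\kappa=C|x_1-x_0||y-y_0|$. Consequently, if $m_1$ and $m_2$ are the mean slopes of $\varphi$ on two adjacent intervals, taken from left to right, then
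\begin{equation}\label{slopes}
m_1>0\ \Longrightarrow\ m_2\ge e^{-\kappa}m_1,\qquad
m_2<0\ \Longrightarrow\ m_1\le e^{-\kappa}m_2 .
\end{equation}
Either interval may reduce to a point.
\end{lemma}

\begin{proof}
Fix $s$ and write $x=x_s$, $\xi=\dot x_s$, $\zeta=b_x(x,y)-b_x(x,y_0)$. Thus $\varphi'(s)=\xi\cdot\zeta$. Let $y_t$ be the segment from $y_0$ to $y$ in $x$-coordinates, and put
\[
k(t)=\bigl[b_{xx}(x,y_t)-b_{xx}(x,y_0)\bigr](\xi,\xi)+t\,\zeta\cdot\ddot x_s .
\]
This is the second derivative in $s$ of $b(x_s,y_t)-b(x_s,y_0)$, with $y_t$ held fixed. So $k(0)=0$ and $k(1)=\varphi''(s)$. Also $k'(0)=0$, because $b_y(x_s,y_0)$ is affine in $s$.

We have $k''=D^2_{pp}\mathcal A(\xi,\xi;\zeta,\zeta)$. Splitting $\zeta$ into its components parallel and orthogonal to $\xi$, we get $k''\ge-C|\xi\cdot\zeta||\xi||\zeta|$ from (A3w). This proves the differential inequality.

By Gronwall's lemma, $\varphi'(s)>0$ implies $\varphi'(t)\ge e^{-\kappa}\varphi'(s)$ for $t>s$. The mean value theorem gives the first implication in \eqref{slopes}. Reversing the segment gives the second.
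\end{proof}

Let $M\ge1$ be an upper bound for $e^\kappa$.

\begin{lemma}\label{sections}
Let $(x_0,y_0)\in\Gamma$. The sets $S_h(y_0)$ and $K(y_0)$ are convex in $y_0$-coordinates. If $x_s$ is the segment from $x_0$ to $x_1$ in these coordinates, then
\begin{align}
u_{y_0}(x_s)&\le Ms\,u_{y_0}(x_1),\label{homothety}\\
\Psi(x_s,y)&\le M u_{y_0}(x_1)&&\text{if }(x_s,y)\in\Gamma,\ s\le\tfrac12,\label{half}\\
\tfrac{d}{ds}\Psi(x_s,y)\big|_{s=1}&\ge e^{-\kappa}\Psi(x_1,y)&&\text{if }(x_1,y)\in\Gamma.\label{radial}
\end{align}
The corresponding statements hold for $v_{x_0}$ on $Y$.
\end{lemma}

\begin{proof}
The function $u_{y_0}$ is the maximum of the functions $\psi=\Psi(\cdot,y)-v_{x_0}(y)$, and each of them satisfies \eqref{slopes} along segments. So each $\psi$ is quasiconvex, and the sublevel sets of $u_{y_0}$ are convex. Since $\psi(x_0)\le0$, \eqref{slopes} gives $\psi(x_s)\le Ms\,\psi(x_1)$ whenever $\psi(x_s)>0$. This proves \eqref{homothety}.

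If $(x_s,y)\in\Gamma$, then $\psi$ increases by $\Psi(x_s,y)\ge0$ on $[0,s]$, and by at most $u_{y_0}(x_1)$ on $[s,1]$. This gives \eqref{half}. For \eqref{radial}, compare the mean slope on $[0,1]$ with the slope at $1$.
\end{proof}

\begin{lemma}\label{volumes}
Let $(x_0,y_0)\in\Gamma$, $S_h=S_h(y_0)$ and $S_h^*=S_h^*(x_0)$. Let $W\subset\overline{\Omega^*}$ be star-shaped about $y_0$ in $x_0$-coordinates.
\begin{enumerate}
\item[(a)] $|S_{2h}|\le C|S_h|$ and $|S^*_{2h}\cap W|\le C|S^*_h\cap W|\le C^2|S_h|$.
\item[(b)] If $|S_h\setminus\Omega|=0$, then $|S_h|\le C|S^*_{Mh}|$ and $|S_h|\le Ch^{n/2}$.
\item[(c)] If $x_0\in\Omega$, then $|S_h|\le C|S^*_{Mh}|$, with $C$ depending also on $\dist(x_0,\partial\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use adapted coordinates. The doubling inequalities follow from \eqref{homothety}. By \eqref{half} and \eqref{dual}, $T^{-1}$ maps almost all of $\frac12(S_h^*\cap W)$ into $S_{Mh}$. This proves (a). Likewise $T$ maps almost all of $\Omega\cap tS_h$ into $S^*_{Mh}$ for $t\le\frac12$. This proves (c) and the first part of (b).

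Let $\E\subset S_h$ be an ellipsoid with centre $z$ and $|S_h|\le C|\E|$. Take $x\in z+\frac12(\E-z)$, $y=T(x)$ and $\psi=\Psi(\cdot,y)-v_{x_0}(y)$. Then $\psi<h$ on $\E$ and $\psi(x)\ge0$. Applying \eqref{slopes} on $[z,2x-z]$ gives $\psi(z)\ge-Mh$. Applying it on segments issuing from $z$ then gives $D\psi(z)\cdot\xi\le Ch$ whenever $z+\xi\in\E$.

Thus $\Psi_x(z,T(x))$ lies in a fixed set of volume at most $Ch^n/|\E|$. The map $y\mapsto\Psi_x(z,y)$ changes volumes by a bounded factor, and so does $T$. Hence $|\E|\le Ch^n/|\E|$.
\end{proof}

\section{Strict convexity}\label{convexity}

In this section the densities are only bounded between positive constants. The argument compares sections based at different points of one contact set. It needs no centred sections and no extension of the potentials beyond $X\times Y$.

\begin{theorem}\label{strict}
Let $(x_0,y_0)\in\Gamma$. If $x_0\in\Omega$, or if $\Omega=\inter X$, then $K(y_0)=\{x_0\}$.
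\end{theorem}

\begin{proof}
Put $\Omega'=X$ if $\Omega=\inter X$, and $\Omega'=\Omega$ otherwise. Among the sets $K(y)$ that meet $\Omega'$, choose one of largest dimension $d$, say $K(\bar y)$. Suppose that $d\ge1$, and fix $x_2\in\Omega'\cap\relint K(\bar y)$.

\medskip
\noindent\textit{Step 1. Choice of the base points.}
Let $y\in\Gamma(x_2)$. On $K(\bar y)$, the function $b(\cdot,y)-b(\cdot,\bar y)$ attains its maximum at $x_2$. By \eqref{slopes} it is constant there, so $K(\bar y)\subset K(y)$. Since $d$ is maximal, invariance of domain gives $x_2\in\relint K(y)$.

For small $h$, the set $S_h^*(x_2)$ meets only those $\mathcal C_j$ which meet $\Gamma(x_2)$. So there are one such piece $\mathcal C$ and a sequence $h\to0$ along which $|S^*_h(x_2)|\le N|S_h^*(x_2)\cap\mathcal C|$. Take $y_0\in\mathcal C\cap\Gamma(x_2)$ as a new base point and put $K=K(y_0)$. Lemma~\ref{volumes}, with the doubling property applied in each piece, gives
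\begin{equation}\label{dominant}
0<|S_h(y_0)|\le C|S^*_h(x_2)\cap\mathcal C|
\end{equation}
along this sequence. In this proof the constants may depend on the chosen points, but not on $h$ or on the number $\Lambda$ below.

Choose $\zeta$ in the interior of the tangent cone of $\mathcal C$ at $y_0$ so that $x\mapsto b_y(x,y_0)\cdot\zeta$ is not constant on $K$. Let $x_1\in K$ maximize this function. It is linear in $y_0$-coordinates, so $x_2$ is not a maximizer. Let $y_s\in\mathcal C$ be the segment in $x_1$-coordinates that leaves $y_0$ with velocity $\zeta$, and put
\[
\phi=v_{x_2}-v_{x_1}=b(x_1,\cdot)-b(x_2,\cdot)+\text{const}.
\]
The derivative of $v$ at $y_0$ in the direction $\zeta$ is $\max_Kb_y(\cdot,y_0)\cdot\zeta$. Hence, for some $c_1>0$ and small $s$,
\begin{equation}\label{spike}
v_{x_1}(y_s)=o(s),\qquad \phi(y_s)\ge c_1s .
\end{equation}

\medskip
\noindent\textit{Step 2. An inclusion.}
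Let $y\in S_h^*(x_2)$. For $x\in K$ put $\psi(x)=v_{x_2}(y)-v_x(y)$. This function differs from $b(x,y)-b(x,y_0)$ by a constant. It vanishes at $x_2$ and is less than $h$ on $K$. The segment from $x_1$ to $x_2$ extends beyond $x_2$ inside $K$, so \eqref{slopes} gives $\psi(x_1)\ge-Ch$. Therefore, for some $C_1$,
\begin{equation}\label{inclusion}
S_h^*(x_2)\cap\mathcal C\subset P\cap\{\phi<h\},\qquad P:=S^*_{C_1h}(x_1)\cap\mathcal C .
\end{equation}

\medskip
\noindent\textit{Step 3. Comparison of volumes.}
Work in $x_1$-coordinates, in which $P$ is convex. We have $\phi\ge-C_1h$ on $P$. Fix a large $\Lambda$. By \eqref{spike}, for small $h$ the point $\hat y=y_{\Lambda h}$ lies in $P$, and $\phi(\hat y)\ge c_1\Lambda h$.

Let $y\in P$ and suppose that $\phi((1-t)y+t\hat y)<h$. Lemma~\ref{almostconvex} applies to $-\phi$ along this segment. The mean slope of $\phi$ on $[t,1]$ is at least $(c_1\Lambda-1)h$, so its mean slope on $[0,t]$ is at least $(c_1\Lambda-1)h/M$. Its increment on $[0,t]$ is at most $(C_1+1)h$. Hence $t\le C/\Lambda$.

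It follows that $P\cap\{\phi\ge h\}$ contains a homothetic copy of $P$ with ratio $1-C/\Lambda$. By \eqref{inclusion} and Lemma~\ref{volumes}(a) at the pair $(x_1,y_0)$,
\[
|S_h^*(x_2)\cap\mathcal C|\le\frac C\Lambda|P|\le\frac C\Lambda|S_h(y_0)| .
\]
For large $\Lambda$ this contradicts \eqref{dominant}.
\end{proof}

\section{A localized monotonicity formula}\label{mono}

Fix $(x_0,y_0)\in\Gamma$ and use adapted coordinates. In this section $u,v,S_h,S_h^*$ stand for $u_{y_0},v_{x_0},S_h(y_0),S_h^*(x_0)$, and $f,g$ are the transformed densities. We call the pair \emph{$(\delta,\varrho,h_0)$-admissible} if $0<\varrho\le\delta$ and the following hold, with $W=\overline{\Omega^*}\cap\overline{B_\varrho}$.
\begin{enumerate}
\item[(H1)] $S_{h_0}\subset B_\varrho$ and $|S_{h_0}\setminus\Omega|=0$.
\item[(H2)] $W$ is star-shaped about $0$. Also $|f/f(0)-1|\le\delta$ on $S_{h_0}$, and $|g/g(0)-1|\le\delta$ on $W$.
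\item[(H3)] $|\{x\in S_h:T(x)\notin W\}|\le\delta|S_h|$ for $0<h\le h_0$.
\end{enumerate}

\begin{theorem}\label{growth}
There is $c_0>0$ with the following property. Given $\eta,\theta\in(0,\frac12)$, there is $\delta>0$ such that at every $(\delta,\varrho,h_0)$-admissible pair:
\begin{enumerate}
\item[(i)] for $h\le h_0$, the section $S_h$ contains a ball of radius $c_*h^{1/2+\eta}$ and has diameter at most $c_*^{-1}h^{1/2-\eta}$; moreover $u\ge c_*|x|^{2+\eta}$ on $X$;
\item[(ii)] if $W$ is convex, then $v\ge c_*|y|^{2+\eta}$ on $W$;
\item[(iii)] for $\tau\le c_*$, there is $h\in[\tau^2,\tau]$ such that $S_{\theta h}$ contains a translate of $c_0\sqrt\theta\,S_h$.
\end{enumerate}
The constant $c_*>0$ may depend on $\eta,\theta,\varrho,h_0$ and the pieces $\mathcal C_j$, but not on the pair.
\end{theorem}

By \eqref{dual} and $\Psi\le C|x||y|$, parts (i) and (ii) imply that for $(x,y)\in\Gamma$
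\begin{equation}\label{holder}
c_*|x|^{1+\eta}\le C|y|,\qquad\text{and}\qquad c_*|y|^{1+\eta}\le C|x|\ \text{ if $W$ is convex and }y\in W .
\end{equation}

\subsection{Monotonicity}
Let $\omega(s)=(1-s)_+^2$ and $\sigma(s)=-\omega'(s)=2(1-s)_+$. For $h\le h_0$, regard $a=u(x)/h$ and $a^*=v(y)/h$ as functions on $\Gamma$. Define
\begin{align*}
G(h)&=\int\omega(a)\,d\gamma+\int_{\{y\in W\}}\omega(a^*)\,d\gamma,\\
D(h)&=\int_{\{y\in W\}}(a^*-a)\bigl(\sigma(a)-\sigma(a^*)\bigr)\,d\gamma\ \ge0 .
\end{align*}
By Lemma~\ref{volumes},
\begin{equation}\label{Gsize}
C^{-1}|S_h|\le G(h)\le C|S_h|\le C^2h^{n/2}.
\end{equation}

\begin{proposition}\label{monotonicity}
At an admissible pair with $\delta$ small,
\begin{equation}\label{formula}
2hG'(h)+D(h)\le(n+C\delta)G(h),\qquad 0<h\le h_0 .
\end{equation}
\end{proposition}

\begin{proof}
If $x\in B_\varrho$ or $y\in B_\varrho$, the constant $\kappa$ in \eqref{radial} is at most $C\delta$. By \eqref{dual} and \eqref{radial}, $\gamma$-almost everywhere,
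\begin{equation}\label{key}
\begin{aligned}
x\cdot Du&\ge(1-C\delta)(u+v)&&\text{if }x\in S_{h_0},\\
y\cdot Dv&\ge(1-C\delta)(u+v)&&\text{if }y\in W .
\end{aligned}
\end{equation}
If $F\ge0$ is Lipschitz on a compact set that is star-shaped about $0$, integration along rays shows that $\int(nF+x\cdot DF)\,dx\ge0$ over that set. Apply this to $\omega(u/h)$ on $X$ and to $\omega(v/h)$ on $W$, and use \eqref{key}. All the resulting integrands are nonnegative. So by (H1) and (H2) we may replace $f(0)\,dx$ and $g(0)\,dy$ by $d\gamma$, at the cost of a factor $1+C\delta$. This gives
\begin{align*}
(n+C\delta)\int\omega(a)\,d\gamma&\ge\int\sigma(a)(a+a^*)\,d\gamma,\\
(n+C\delta)\int_{\{y\in W\}}\omega(a^*)\,d\gamma&\ge\int_{\{y\in W\}}\sigma(a^*)(a+a^*)\,d\gamma .
\end{align*}
Restrict the first right-hand side to $\{y\in W\}$ and add. Since
\[
\bigl(\sigma(a)+\sigma(a^*)\bigr)(a+a^*)=2a\sigma(a)+2a^*\sigma(a^*)+(a^*-a)\bigl(\sigma(a)-\sigma(a^*)\bigr),
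\]
we obtain
\[
(n+C\delta)G\ge2hG'-2\int_{\{y\notin W\}}a\sigma(a)\,d\gamma+D .
\]
The function $a\sigma(a)$ is bounded and vanishes for $x\notin S_h$. By (H3) and \eqref{Gsize}, the last integral is at most $C\delta G$.
\end{proof}

The function $u$ is Lipschitz and $X$ is convex, so $S_{h_0}$ contains a ball of radius $h_0/C$. Divide \eqref{formula} by $hG$, integrate, and use $G(h)\le Ch^{n/2}$. We find
\begin{equation}\label{budget}
\int_h^{h_0}\frac{D(t)}{G(t)}\,\frac{dt}t\le C(h_0)+C\delta\log\frac1h .
\end{equation}

\subsection{Good and bad scales}

\begin{proof}[Proof of Theorem~\ref{growth}]
Call $h\le h_0$ \emph{good} if $D(h)\le\varepsilon G(h)$, where $\varepsilon$ will be chosen below.

\medskip
\noindent\textit{Step 1. Sections at a good scale.}
We claim that if $\varepsilon$ and $\delta$ are small depending on $\theta$, then for good $h$
\begin{equation}\label{good}
S_{\theta h}\ \text{contains a translate of}\ c_0\sqrt\theta\,S_h,
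\end{equation}
with $c_0=c_0(n)$.

Where $a^*<a<1$, the integrand of $D$ equals $2(a-a^*)^2$. By \eqref{key}, $(2u-x\cdot Du)_+\le(u-v)_++C\delta u$ on $S_h$. So Cauchy--Schwarz, (H3) and \eqref{Gsize} give
\[
\int_{S_h}(2u-x\cdot Du)_+\,dx\le C(\sqrt\varepsilon+\delta)\,h|S_h| .
\]
Put $\rho=\sqrt{\theta/2}$. Differentiating $r^{-2}u(rx)$ in $r$, we get for almost every $x\in S_h$
\[
\rho^{-2}u(\rho x)\le u(x)+R(x),\qquad R(x)=\int_\rho^1r^{-3}(2u-x\cdot Du)_+(rx)\,dr .
\]
Since $rS_h\subset S_h$, we have $\int_{S_h}R\le C\rho^{-n-3}(\sqrt\varepsilon+\delta)h|S_h|$. For small $\varepsilon$ and $\delta$, it follows that $R\le h$ on at least half of $S_h$. There $u(\rho x)<\theta h$.

Thus the convex set $S_{\theta h}\cap\rho S_h$ fills at least half of the convex set $\rho S_h$. After normalizing $\rho S_h$ by John's lemma, we see that it contains a translate of a fixed multiple of $\rho S_h$. This proves \eqref{good}.

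Part (iii) follows. Indeed, if $\delta$ is small compared with $\varepsilon$, then \eqref{budget} shows that $[\tau^2,\tau]$ contains a good height for all small $\tau$.

\medskip
\noindent\textit{Step 2. Iteration.}
Let $\eta'>0$. Apply Step~1 with a number $\theta'$ so small that $c_0\sqrt{\theta'}/(2M)\ge(\theta')^{1/2+\eta'}$, and with the corresponding $\varepsilon$. Starting from $h_0$, define decreasing heights $h_j$ as follows. Recall from \eqref{homothety} that $S_{h_j/2}\supset(2M)^{-1}S_{h_j}$.

If $[h_j/2,h_j]$ contains a good height $h$, put $h_{j+1}=\theta'h$. Then $S_{h_{j+1}}$ contains a translate of $(h_{j+1}/h_j)^{1/2+\eta'}S_{h_j}$. Otherwise put $h_{j+1}=h_j/2$.

Each step of the second kind contributes at least $\varepsilon\log2$ to \eqref{budget}. So the number of such steps above height $h$ is at most $C(h_0,\varepsilon)+C\delta\varepsilon^{-1}\log(1/h)$, and each loses only the factor $2M$. If $\delta$ is small compared with $\varepsilon\eta'$, we conclude that $S_h$ contains a ball of radius $c_*h^{1/2+2\eta'}$.

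Since $S_h$ is convex and $|S_h|\le Ch^{n/2}$, its diameter is at most a constant times $h^{1/2-2(n-1)\eta'}$. Taking $\eta'$ small gives (i).

\medskip
\noindent\textit{Step 3. The dual potential.}
Suppose that $W$ is convex. The map $T$ sends $\frac12S_h$ into $S^*_{Mh}$. By (H3) and Lemma~\ref{volumes}(a), if $\delta$ is small then $|S_h^*\cap W|$ is comparable to $|S_h|$, and hence to $G(h)$. Where $a<a^*<1$, the integrand of $D$ again equals $2(a-a^*)^2$. Steps~1 and~2 therefore apply to $v$ and the convex sets $S_h^*\cap W$, using the second inequality of \eqref{key}. This gives (ii).
\end{proof}

\section{Global regularity}\label{globalsec}

Theorem~\ref{growth} bounds the eccentricity of the sections by a small power of their height. In normalized sections the cost therefore becomes bilinear and $C^{1,\alpha}$ boundaries become flat. We now use this to reach the range of perturbation theory.

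Consider a local problem with source $U$, target $V$, potential $u$ and cost $-\Psi$. We assume that $T$ is a homeomorphism from $\overline U\cap B_4$ onto a relatively open subset of $\overline V\cap B_8$, that it pushes $f$ forward to $g$ on its image, and that
\begin{equation}\label{support}
u(x')\ge u(x)+\Psi(x',T(x))-\Psi(x,T(x)),\qquad x,x'\in\overline U\cap B_4 .
\end{equation}
We call the problem \emph{$\varepsilon$-flat} if the following hold.
\begin{itemize}
\item In $B_8$, either $U$ and $V$ both equal $B_8$, or both are supergraphs in the direction $e_n$ of functions with $C^{1,\alpha}$ norm at most $\varepsilon$.
\item $|f-1|\le\varepsilon$, $|g-1|\le\varepsilon$, and $\|\Psi-x\cdot y\|_{C^3(B_8\times B_8)}\le\varepsilon$.
\item $|u-\frac12|x|^2|\le\varepsilon$ on $U\cap B_4$.
\end{itemize}
We use two perturbation results.
\begin{enumerate}
\item[(P1)] If $\varepsilon=\varepsilon(n,\alpha)$ is small and also $[f]_\alpha,[g]_\alpha\le\varepsilon$, then $T\in C^{1,\alpha}(\overline U\cap B_{1/2})$. This is Proposition~\ref{epsreg}.
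\item[(P2)] In the case without boundary, if $\varepsilon=\varepsilon(n,p)$ is small, then $\|u\|_{W^{2,p}(B_{r_0})}\le C(n,p)$, with $r_0=r_0(n)>0$. This is the local estimate of Chen--Figalli~\cite{CF17} for almost bilinear costs and almost constant densities.
\end{enumerate}

\begin{lemma}\label{blowup}
Fix $\alpha\in(0,1)$. Let $\eta$ be small, and then $\delta$ small. Let $(x_k,y_k)\in\Gamma$ be $(\delta,\varrho,h_0)$-admissible pairs with $W$ convex, near which the densities are uniformly continuous. Suppose that near each pair $\Gamma$ is the graph of a homeomorphism $T:\overline U\to\overline V$, where $V=\Omega^*$. Let $\tau_k\to0$, and assume one of the following.
\begin{enumerate}
\item[(a)] This description holds on the balls of radius $\tau_k^{1/3}$ about $x_k$ and $y_k$, and these balls lie in $U$ and $V$.
\item[(b)] The pair is independent of $k$, it lies in $\partial U\times\partial V$, and both boundaries are $C^{1,\alpha}$ there.
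\end{enumerate}
Then for every $\varepsilon>0$ and all large $k$ there are $h\in[\tau_k^2,\tau_k]$ and linear substitutions of the adapted coordinates, with singular values between $h^{1/2+2\eta}$ and $h^{1/2-2\eta}$, that make the problem $\varepsilon$-flat. Here the cost and the densities are multiplied by suitable constants. If the densities are $C^\alpha$, their seminorms also become less than $\varepsilon$.
\end{lemma}

\begin{proof}
It suffices to prove the assertion along a subsequence. Let $\theta$ be a small constant, fixed in Step~1, and take $h$ from Theorem~\ref{growth}(iii). Choose a linear map $L$ such that $L^{-1}S_h$ contains a unit ball and lies in $B_{2n}$. Substitute $x=L\tilde x$ and $y=hL^{-T}\tilde y$, divide $u,v,\Psi$ by $h$, and drop the tildes.

By Theorem~\ref{growth}(i), the singular values of both substitutions lie between constant multiples of $h^{1/2+\eta}$ and $h^{1/2-\eta}$. Since $\eta$ is small, $\Psi\to x\cdot y$ in $C^3_{\rm loc}$, and the relative oscillations and H\"older seminorms of the densities tend to zero. The domains converge to $H=H^*=\R^n$ in case (a). In case (b) they converge in $C^{1,\alpha}_{\rm loc}$ to half-spaces $H,H^*$ with inner unit normals $\nu,\nu^*$.

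By \eqref{holder} and \eqref{taylor}, we also have $\Psi(x,y)=x\cdot y+o(1)$ for $y=T(x)$ whenever one of the two points stays bounded. The ratio $m$ of the source density to the target density is comparable to $(\det L)^2/h^n$. So $m\le C$ by Lemma~\ref{volumes}(b).

\medskip
\noindent\textit{Step 1. Compactness.}
By \eqref{homothety}, $|x|\le Cu(x)$ wherever $u\ge1$. Let $y=T(x)\in V\cap B_{c_1}$, with $c_1$ small. Then $u(x)+v(y)\le c_1|x|+o(1)$, which forces $u(x)<1$ and $v(y)<1$.

Thus $V\cap B_{c_1}$ lies in the image of $\{u<1\}$, and hence $m\ge1/C$. It also lies in the convex set $\{v<1\}\cap W$, which has bounded volume by Lemma~\ref{volumes}(a). So this convex set lies in $B_C$. Exchanging the variables in the same argument, we find that $T$ is bounded on $U\cap B_{c_2}$ for some $c_2>0$.

Along a subsequence, therefore, $u$ converges uniformly to a convex Lipschitz function $u_\infty\ge0$ on $\overline H\cap B_{c_2}$, with $u_\infty(0)=0$ and $Du_\infty\in\overline{H^*}$. We may also assume that $m$ converges.

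The convex set $\{u<\theta\}$ contains $0$ and a ball of radius $c_0\sqrt\theta$. Its volume is at most $C\theta^{n/2}$, by Lemma~\ref{volumes}(b) and $m\ge1/C$. So it lies in $B_{C\sqrt\theta}$. We fix $\theta$ so that $C\sqrt\theta<c_2/4$. Then
\begin{equation}\label{compactsec}
u_\infty\ge\theta\quad\text{outside }B_{c_2/4}.
\end{equation}

\medskip
\noindent\textit{Step 2. Obliqueness.}
In case (b), $u_\infty$ is nondecreasing in the direction $\nu^*$. Put $t=(\nu\cdot\nu^*)_+$ and suppose that $t<\frac14$. The point $\frac{c_2}2(t\nu-\nu^*)$ lies in $\overline H\setminus B_{c_2/4}$, and the value of $u_\infty$ there is at most $u_\infty(\frac{c_2}2t\nu)\le Ct$. By \eqref{compactsec}, $\nu\cdot\nu^*\ge1/C$. After a bounded linear substitution that preserves $x\cdot y$, we may assume $\nu=\nu^*=e_n$.

\medskip
\noindent\textit{Step 3. The limit equation.}
Let $y\in H^*$ be a subgradient of $u_\infty$ at exactly one point $x$ of its domain. Almost every subgradient in $H^*$ has this property. The function $\Psi(\cdot,y)-u$ has local maxima over $\overline U$ at points $z_k\to x$.

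If $z_k\in\partial U$, then $y=T(z_k)-t_ke_n+o(1)$ with $t_k\ge0$ and $T(z_k)\in\partial V$. For large $k$ this is impossible, because $y_n>0$. So $z_k\in U$, and $T(z_k)=y$. Passing to the limit in the conservation of mass, we get
\[
|\partial u_\infty(B)\cap H^*|=m|B|
\]
for Borel subsets $B$ of the domain of $u_\infty$.

In case (b), extend $u_\infty$ evenly across $\{x_n=0\}$. The extension is convex, and by the last identity its Monge--Amp\`ere measure does not charge that hyperplane. In both cases, then, $\det D^2u_\infty=m$ in the Alexandrov sense on the section $\{u_\infty<\theta\}$, which is compactly contained in the domain by \eqref{compactsec}.

By the interior theory of Pogorelov and Calabi \cite[Chapter~3]{F}, $u_\infty$ is smooth and uniformly convex near $0$, with uniform bounds. In case (b) its Hessian at $0$ is block diagonal. A bounded block diagonal substitution makes this Hessian the identity, and a dilation depending on $\varepsilon$ then makes the problem $\varepsilon$-flat for large $k$. The inclusion $T(\overline U\cap B_4)\subset B_8$ follows from \eqref{support} and the closeness of $u$ to $\frac12|x|^2$ on a larger ball, as in Step~1 of Proposition~\ref{epsreg}.
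\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Theorem~\ref{strict} applies to both potentials. So the compact set $\Gamma$ is the graph of a bijection, which proves (i). By compactness, the diameters of $S_h$, $S_h^*$ and $T(S_h)$ tend to zero uniformly in the base pair.

Let $f,g$ be continuous. For every $\delta$, all pairs of $\Gamma$ are then admissible with the same $\varrho$ and $h_0$, and $W$ is convex. The H\"older estimates in (ii) follow from \eqref{holder}.

Fix $p<\infty$ and a small $\eta$. For $x\in\Omega$ let $s=\min\{\dist(x,\partial\Omega),s_0\}$. By \eqref{holder}, the distance from $T(x)$ to $\partial\Omega^*$ is at least a constant times $s^{1+\eta}$. So if $s_0$ is small, Lemma~\ref{blowup}(a) applies at every $x$, with $\tau=s^4$. By (P2) and scaling, there is a ball $B^x$ centred at $x$, of radius at most $s/10$, such that
\[
\int_{5B^x}|D^2u|^p\le C_*\,s^{-C(n,p)\eta}|B^x| ,
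\]
with $C_*$ independent of $x$. Vitali's covering lemma gives
\[
\int_\Omega|D^2u|^p\le C_*'\int_\Omega\dist(x,\partial\Omega)^{-C(n,p)\eta}\,dx .
\]
The domain $\Omega$ is Lipschitz by (A2), so the right side is finite for small $\eta$. This completes (ii).

For (iii), apply Lemma~\ref{blowup} and (P1) at each interior point and at each boundary point, and use $Du=b_x(x,T)$. Part (iv) follows from (iii) and Lemma~\ref{bootstrap}.
\end{proof}

\section{Singularities in optimal transportation}\label{singsec}

Assume the hypotheses of Theorem~\ref{singular}. If $x_0\in\Omega$ and $\dim\partial u(x_0)\le1$, then $\Gamma(x_0)$ is contained in a segment in $x_0$-coordinates and contains both of its ends. The two ends coincide when $u$ is differentiable at $x_0$.

\begin{lemma}\label{admissible}
Let $x_0\in\Omega$ satisfy $\dim\partial u(x_0)\le1$, and let $p$ be an end of $\Gamma(x_0)$. For every $\delta>0$ the pair $(x_0,p)$ is $(\delta,\varrho,h_0)$-admissible for some $\varrho,h_0$. If $p\notin Z$, then all nearby pairs of $\Gamma$ are admissible with the same $\varrho,h_0$, and with $W$ convex.
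\end{lemma}

\begin{proof}
For small $\varrho$, only pieces $\mathcal C_j$ containing $p$ meet $W$, so $W$ is star-shaped. If $p\in\Omega^*$, then $W$ is a ball. If $p\in\partial\Omega^*\setminus Z$, a dense open subset of the boundary near $p$ is locally contained in a single $\mathcal C_j$. In $x$-coordinates, for any $x\in X$, the second fundamental form is nonnegative on that subset, and hence everywhere near $p$. So $W$ is convex for all nearby base pairs.

Let $(\hat x,\hat y)\in\Gamma$ be a base pair near $(x_0,p)$. By Theorem~\ref{strict} and compactness, $S_h(\hat y)$ shrinks to $x_0$ as $(\hat x,\hat y)\to(x_0,p)$ and $h\to0$. This gives (H1) and (H2). It also gives (H3) when $\Gamma(x_0)=\{p\}$.

Otherwise $\partial u_p(x_0)$ is a segment with one end at $0$. Let $e$ be its direction in adapted coordinates, and let $\lambda>0$. If $(\hat x,\hat y)$ is close to $(x_0,p)$, then almost everywhere in a small fixed neighbourhood of $x_0$
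\[
D_eu_{\hat y}\ge-\lambda,\qquad\text{and}\qquad D_eu_{\hat y}\ge c_\varrho>0\ \text{ where }T\notin W .
\]
Here $c_\varrho$ does not depend on $\lambda$.

For small $h$, the first inequality shows that $S_h=S_h(\hat y)$ contains a segment of length $h/\lambda$ parallel to $e$. By convexity, its projection onto $e^\perp$ has measure at most $n\lambda|S_h|/h$. On each line parallel to $e$, the integral of $D_eu_{\hat y}$ over $S_h$ is at most $h$. Integrating over these lines gives
\[
c_\varrho\,|\{x\in S_h:T(x)\notin W\}|\le(n+1)\lambda|S_h| .
\]
For small $\lambda$ this is (H3).
\end{proof}

\begin{lemma}\label{middle}
If $x_0\in\Omega$ and $\dim\partial u(x_0)=1$, then $\Gamma(x_0)$ consists of its two ends $p_1,p_2$, and both lie on $\partial\Omega^*$.
\end{lemma}

\begin{proof}
By Lemma~\ref{sections}, $v_{x_0}$ vanishes on the segment $[p_1,p_2]$. So every point of $\overline{\Omega^*}$ on this segment belongs to $\Gamma(x_0)$. It suffices to exclude such a point $p_3\in\mathcal C_j$ strictly between $p_1$ and $p_2$.

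Let $x\in S_h(p_3)$. The function $y\mapsto b(x,y)-b(x_0,y)$ satisfies \eqref{slopes} on $[p_1,p_2]$. Its increment from $p_3$ to $p_i$ is $u_{p_3}(x)-u_{p_i}(x)$, which is less than $h$ for $i=1,2$. Hence both increments are at least $-Ch$, where constants now depend on the points. We deduce that
\[
u_{p_1}(x)\le Ch,\qquad |u_{p_3}(x)-u_{p_1}(x)|\le Ch .
\]
By Lemma~\ref{admissible} and Theorem~\ref{growth}, the first inequality gives $|x-x_0|^{2+\eta}\le Ch$. The function $u_{p_3}-u_{p_1}$ is smooth, with nonzero gradient at $x_0$. Therefore
\[
|S_h(p_3)|\le Ch^{1+\frac{n-1}{2+\eta}},\qquad |x-x_0|^{2+\eta}\le Cu_{p_3}(x).
\]
By duality, the second bound gives $v_{x_0}(y)\le C|y-p_3|^{(2+\eta)/(1+\eta)}$. So
\[
|S_h^*(x_0)\cap\mathcal C_j|\ge C^{-1}h^{n(1+\eta)/(2+\eta)} .
\]
For $\eta<1/n$ and small $h$, these estimates contradict Lemma~\ref{volumes}(a).
\end{proof}

\begin{proposition}\label{interface}
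Suppose that $x_0\in\Omega$, $\dim\partial u(x_0)=1$, and neither end of $\Gamma(x_0)$ lies in $Z$. Then $\Sigma$ is a smooth hypersurface near $x_0$, and every nearby point of $\Sigma$ satisfies the same assumptions.
\end{proposition}

\begin{proof}
By Lemma~\ref{middle}, $\Gamma(x_0)=\{p_1,p_2\}$. Take small disjoint closed neighbourhoods $V_i$ of $p_i$ in $\overline{\Omega^*}$, and put
\[
u_i=\max_{y\in V_i}\{b(\cdot,y)-v(y)\}.
\]
Near $x_0$ we have $u=\max\{u_1,u_2\}$, and $u_1-u_2$ is strictly monotone at a uniform rate in some direction. So $\{u_1=u_2\}$ is a Lipschitz graph through $x_0$, separating $U_1=\{u_1>u_2\}$ from $U_2=\{u_2>u_1\}$.

By Lemma~\ref{admissible} and \eqref{holder}, the part of $\Gamma$ near $(x_0,p_i)$ is the graph of an injective map $T_i$ on $\overline{U_i}$. This map and its inverse are H\"older continuous with exponent $\frac12$. Its image is a neighbourhood of $p_i$ in $\overline{\Omega^*}$, because $K(p_i)=\{x_0\}$.

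At each point of $\overline{U_i}$ the maximizer defining $u_i$ is unique. So $u_i$ is differentiable there, with $Du_i=b_x(x,T_i)$. It follows that $\Sigma=\{u_1=u_2\}$ near $x_0$, and that this graph is differentiable everywhere, with normal
\begin{equation}\label{normal}
Du_1-Du_2=b_x(x,T_1)-b_x(x,T_2)\ne0 .
\end{equation}
In particular $\Sigma\in C^{1,1/2}$.

Lemma~\ref{blowup}(b), with $U=U_i$, and (P1) now give $u_i\in C^{2,1/2}(\overline{U_i})$ near $x_0$. If both $u_i$ are $C^{k,1/2}$ up to $\Sigma$, then $\Sigma\in C^{k,1/2}$ by \eqref{normal}, and both $u_i$ are $C^{k+1,1/2}$ by Lemma~\ref{bootstrap}. So $\Sigma$ is smooth. The last assertion holds because $Z$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{singular}]
Near a point $x\notin\Sigma$ the map $T$ is continuous, and it is injective by Theorem~\ref{strict}. Invariance of domain gives $T(x)\in\Omega^*$. Lemmas~\ref{admissible} and~\ref{blowup}(a), (P1) and interior Schauder estimates show that $u$ is smooth near $x$.

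Let $E$ be the set of points of $\Sigma$ not covered by Proposition~\ref{interface}. It is relatively closed. The points with $\dim\partial u\ge2$ form a set of dimension at most $n-2$, by \cite[Theorem~4.1]{AAC}.

Let $x\in E$ satisfy $\dim\partial u(x)\le1$. We claim that an end of $\Gamma(x)$ lies in $Z$. In dimension one this is the definition of $E$. If $\Gamma(x)=\{p\}$ with $p\notin Z$, then Lemma~\ref{admissible} and \eqref{holder} make $\Gamma$ single-valued near $x$, contrary to $x\in\Sigma$. This proves the claim.

Let $Z'\subset Z$ be the set of these ends. By Theorem~\ref{strict}, each $p\in Z'$ determines its point $x=\pi(p)$. By Lemma~\ref{admissible} and \eqref{holder}, for every $\eta>0$,
\[
|\pi(q)-\pi(p)|\le C_{p,\eta}|q-p|^{1/(1+\eta)},\qquad p,q\in Z'.
\]
On each set $\{p\in Z':C_{p,\eta}\le j\}$ the map $\pi$ is H\"older continuous with this exponent. Hence $\dim_\HH\pi(Z')\le(1+\eta)(n-2)$. Letting $\eta\to0$ gives $\dim_\HH E\le n-2$.
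\end{proof}

\appendix
\section{Regularity near a flat boundary}\label{flat}

For general costs, statements of the following type were proved by De Philippis--Figalli~\cite{DF} in the interior and by Chen--Figalli~\cite{CF15} at $C^2$ boundaries. Miura--Otto~\cite{MO} treated $C^{1,\alpha}$ boundaries for the quadratic cost. We need general costs together with $C^{1,\alpha}$ boundaries, so we include a proof. It uses harmonic approximation, as in \cite{GO,MO}, and does not use (A3w).

\begin{proposition}\label{epsreg}
There is $\varepsilon=\varepsilon(n,\alpha)>0$ such that, for every $\varepsilon$-flat problem with $[f]_\alpha,[g]_\alpha\le\varepsilon$, we have $T\in C^{1,\alpha}(\overline U\cap B_{1/2})$.
\end{proposition}

\begin{proof}
Let $H$ be $\R^n$ or $\{x_n>0\}$, according to the case. In Steps~1--3 we assume that $T$ is a local homeomorphism as in Section~\ref{globalsec}, that $|f-1|,|g-1|\le\delta$, that the boundary graphs have $C^1$ norm at most $\delta$, and that
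\begin{equation}\label{approxsupport}
u(x')\ge u(x)+(x'-x)\cdot T(x)-\delta|x'-x|,\qquad x,x'\in\overline U\cap B_4 .
\end{equation}
Extend $u$ to $B_4$ by taking the supremum of the right side over $x$. The extension is uniformly Lipschitz. Extend $f,g$ by zero, and put
\[
w=u-\tfrac12|x|^2,\qquad d=T-x,\qquad \mathsf e=\|w\|_{L^2(U\cap B_4)}+\delta/\delta_0 ,
\]
where $\delta_0$ is small. We assume $\mathsf e\le\delta_0$. Note that $Dw=d+O(\delta)$ almost everywhere in $U$.

\medskip
\noindent\textit{Step 1. Uniform closeness.}
As $\delta_0\to0$, $w$ tends to zero uniformly on $U\cap B_4$. So \eqref{approxsupport} gives
\[
(x'-x)\cdot d(x)\le\tfrac12|x'-x|^2+o(1),\qquad x,x'\in U\cap B_4 .
\]
For $x\in\overline{B_3}$ this bounds the tangential components of $d$, and bounds $d_n$ from above. It also bounds $d_n$ from below away from $\partial H$. Near $\partial H$ we use $T_n\ge-\delta$ instead. Thus $d\to0$ uniformly on $\overline U\cap\overline{B_3}$.

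By connectedness, $T(\overline U\cap B_3)$ contains $\overline V\cap B_{5/2}$. Hence
\begin{equation}\label{push}
\int_{B_3}\bigl(\varphi(T)-\varphi\bigr)f\,dx=\int\varphi\,(g-f)\,dx\qquad\text{for }\varphi\in C_c(B_2).
\end{equation}

\medskip
\noindent\textit{Step 2. A Caccioppoli inequality.}
Taking $x'=T(x)$ in \eqref{approxsupport}, which is allowed for the extension, gives $w(T)-w\ge\frac12|d|^2-\delta|d|$. Let $\chi\in C_c^\infty(B_2)$ satisfy $0\le\chi\le1$ and equal one on $B_1$. Put $\mu=\frac12(\chi^2(T)+\chi^2)$. Then
\begin{align*}
(\chi^2w)(T)-\chi^2w&=\mu\,\bigl(w(T)-w\bigr)+\tfrac12\bigl(\chi^2(T)-\chi^2\bigr)\bigl(w(T)+w\bigr)\\
&\ge\tfrac14\mu|d|^2-C\bigl(\delta^2+w^2+w(T)^2\bigr).
\end{align*}
We insert this in \eqref{push}. Translating by $2\delta e_n$ and using the Lipschitz bound, we have $\|w\|_{L^2(V\cap B_{7/2})}\le C\mathsf e$, which controls the term $w(T)^2$.

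Next, $|g-f|\le2\delta$ outside the slab $\{|x_n|\le\delta\}$. In the boundary case, the trace inequality on $\{x_n=\delta\}$ and the Lipschitz bound control the integral over the slab. Together they give
\[
\Bigl|\int\chi^2w\,(g-f)\,dx\Bigr|\le C\delta\bigl(\mathsf e+\|\chi d\|_{L^2(U)}\bigr).
\]
Since $\chi^2\le2\mu$, the last term can be absorbed. We obtain
\begin{equation}\label{cacc}
\|d\|_{L^2(U\cap B_1)}\le C\mathsf e .
\end{equation}

\medskip
\noindent\textit{Step 3. Harmonic approximation.}
Consider a sequence of problems with $\delta_0\to0$, so that $\mathsf e\to0$ and $\delta=o(\mathsf e)$. By \eqref{cacc}, the functions $w(\cdot+2\delta e_n)/\mathsf e$ are bounded in $W^{1,2}(H\cap B_{3/4})$. A subsequence converges weakly in this space and strongly in $L^2$.

For $\varphi\in C_c^\infty(B_{1/2})$, \eqref{push} and \eqref{cacc} give
\[
\int_U D\varphi\cdot d\,dx=O(\delta+\mathsf e^2)=o(\mathsf e).
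\]
So the limit is harmonic in $H\cap B_{1/2}$ with zero Neumann data on $\partial H$. In the boundary case it extends evenly. We take its Taylor polynomial of degree two.

This proves the following. For every small $\theta$ there is $\delta_0$ such that, if $\mathsf e\le\delta_0$, then
\[
\|w-P\|_{L^2(U\cap B_{5\theta})}\le C\theta^{3+n/2}\mathsf e
\]
for a harmonic polynomial $P=P(0)+q\cdot x+\frac12x\cdot Qx$ with coefficients bounded by $C\mathsf e$. In the boundary case $P$ is even in $x_n$.

Substitute $x=\theta e^{-Q/2}\tilde x$ and $y=q+\theta e^{Q/2}\tilde y$, and put $\tilde u=\theta^{-2}(u-P(0)-q\cdot x)$. These substitutions preserve $H$. They also preserve the ratio of the densities, since $Q$ is traceless. Fix $\beta\in(\alpha,1)$, then $\theta$ small, and then $\delta_0$. We get
\begin{equation}\label{improve}
\|\tilde w\|_{L^2(\tilde U\cap B_4)}\le C\theta\mathsf e+C_\theta\mathsf e^2\le\theta^\beta\mathsf e .
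\end{equation}
By Step~1, the new map again sends $B_4$ into $B_8$.

\medskip
\noindent\textit{Step 4. Iteration.}
Let $\hat x\in\partial U\cap B_1$, so that $\hat y=T(\hat x)\in\partial V$. Move $(\hat x,\hat y)$ to the origin and subtract $\Psi(\cdot,\hat y)$ and $\Psi(\hat x,\cdot)$ from the cost. By linear substitutions close to the identity, and constant multiples of the cost and the densities, we arrange that both tangent planes are $\{x_n=0\}$, that $\Psi_{xy}(0,0)=I$, and that $f(0)=g(0)=1$. After a fixed dilation, Steps~1--3 apply, with $\mathsf e\to0$ as $\varepsilon\to0$.

We iterate \eqref{improve}. After $k$ steps, the accumulated substitutions are $\theta^k$ times block diagonal matrices close to the identity, with a horizontal translation in $y$. This translation is $O(\theta^k)$, because $T(0)=0$ lies in the current ball. The H\"older bounds on the data and the $C^3$ bound on $\Psi$ therefore give $\delta_k\le C\varepsilon\theta^{k\alpha}$. Hence
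\[
\mathsf e_{k+1}\le\theta^\beta\mathsf e_k+C\delta_0^{-1}\varepsilon\theta^{(k+1)\alpha}.
\]
For small $\varepsilon$ the iteration continues, with $\mathsf e_k\le o(1)\theta^{k\alpha}$ as $\varepsilon\to0$. This bound also keeps the accumulated matrices close to the identity. By \eqref{cacc},
\begin{equation}\label{campanato}
\inf_{\ell\ \rm affine}\ \int_{U\cap B_r(\hat x)}|T-\ell|^2\,dx\le Cr^{n+2+2\alpha}.
\end{equation}

Now let $\hat x$ be an interior point at distance $\rho$ from $\partial U$. The iteration at a nearest boundary point gives \eqref{campanato} for $r\ge\rho$. It also shows that the interior problem about $\hat x$, at a scale comparable to $\rho$, has $\mathsf e\le o(1)\rho^\alpha$. The same iteration with $H=\R^n$ then gives \eqref{campanato} for $r\le\rho$. If there is no boundary nearby, we start that iteration at unit scale. Campanato's theorem completes the proof.
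\end{proof}

\begin{lemma}\label{bootstrap}
Suppose that the cost, the densities and $\partial V$ are smooth, and that $T$ maps $\partial U$ to $\partial V$. If, near a boundary point, $\partial U\in C^{k,\alpha}$ and $u\in C^{k,\alpha}(\overline U)$ for some $k\ge2$, then $u\in C^{k+1,\alpha}(\overline U)$ near that point.
\end{lemma}

\begin{proof}
The matrix $A=D^2u-b_{xx}(x,T)=b_{xy}DT$ is positive definite, and $\det A$ is a smooth positive function of $(x,Du)$. So $u$ is smooth in $U$. Differentiating the equation gives $\mathcal Lu_l\in C^{k-2,\alpha}(\overline U)$, where $\mathcal L=A^{ij}\partial_{ij}$.

Compose $T$ with a smooth defining function of $V$, and write the result as $z=\Pi(x,Du)$. Then $\mathcal Lz\in C^{k-2,\alpha}(\overline U)$ and $z=0$ on $\partial U$. Schauder theory for the Dirichlet problem gives $z\in C^{k,\alpha}(\overline U)$.

On $\partial U$ the vector $Dz$ is normal and equals $A\Pi_p$. Hence $\Pi_p$ is strictly oblique. Each $u_l$ satisfies
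\[
\Pi_p\cdot Du_l=z_l-\Pi_{x_l}\in C^{k-1,\alpha}\quad\text{on }\partial U .
\]
Schauder theory for the oblique problem gives $u_l\in C^{k,\alpha}(\overline U)$; see \cite[Sections~6.4 and~6.7]{GT}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAC} G. Alberti, L. Ambrosio and P. Cannarsa, \emph{On the singularities of convex functions}, Manuscripta Math. 76 (1992).

\bibitem{C92} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials}, Comm. Pure Appl. Math. 45 (1992).

\bibitem{C96} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials. II}, Ann. of Math. 144 (1996).

\bibitem{CF15} S. Chen and A. Figalli, \emph{Boundary $\varepsilon$-regularity in optimal transportation}, Adv. Math. 273 (2015).

\bibitem{CF17} S. Chen and A. Figalli, \emph{Partial $W^{2,p}$ regularity for optimal transport maps}, J. Funct. Anal. 272 (2017).

\bibitem{P} S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu, \emph{Optimal transport to non-convex polyhedral domains}, arXiv preprint, October 2026.

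\bibitem{P2} S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu, \emph{Hausdorff dimension of the singular set in optimal transport}, arXiv:2610.28228.

\bibitem{CLL} S. Chen, Y. Li and J. Liu, \emph{Optimal (partial) transport to non-convex polygonal domains}, arXiv:2311.15655.

\bibitem{CLW} S. Chen, J. Liu and X.-J. Wang, \emph{Global regularity for the Monge--Amp\`ere equation with natural boundary condition}, Ann. of Math. 194 (2021).

\bibitem{CT} T. C. Collins and F. Tong, \emph{Boundary regularity of optimal transport maps on convex domains}, arXiv:2507.05395.

\bibitem{DF} G. De Philippis and A. Figalli, \emph{Partial regularity for optimal transport maps}, Publ. Math. Inst. Hautes \'Etudes Sci. 121 (2015).

\bibitem{F} A. Figalli, \emph{The Monge--Amp\`ere equation and its applications}, European Mathematical Society, 2017.

\bibitem{FK} A. Figalli and Y.-H. Kim, \emph{Partial regularity of Brenier solutions of the Monge--Amp\`ere equation}, Discrete Contin. Dyn. Syst. 28 (2010).

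\bibitem{FKM} A. Figalli, Y.-H. Kim and R. J. McCann, \emph{H\"older continuity and injectivity of optimal maps}, Arch. Ration. Mech. Anal. 209 (2013).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{GO} M. Goldman and F. Otto, \emph{A variational proof of partial regularity for optimal transportation maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{GK} N. Guillen and J. Kitagawa, \emph{On the local geometry of maps with $c$-convex potentials}, Calc. Var. Partial Differential Equations 52 (2015).

\bibitem{HW} Y. Hong and F. Wang, \emph{Boundary $C^{2,\gamma}$ regularity for optimal transport potentials under the A3s MTW condition}, arXiv:2611.24027.

\bibitem{KM} Y.-H. Kim and R. J. McCann, \emph{Continuity, curvature, and the general covariance of optimal transportation}, J. Eur. Math. Soc. 12 (2010).

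\bibitem{LT} J. Liu and N. S. Trudinger, \emph{On Pogorelov estimates for Monge--Amp\`ere type equations}, Discrete Contin. Dyn. Syst. 28 (2010).

\bibitem{LTW} J. Liu, N. S. Trudinger and X.-J. Wang, \emph{Interior $C^{2,\alpha}$ regularity for potential functions in optimal transportation}, Comm. Partial Differential Equations 35 (2010).

\bibitem{L} G. Loeper, \emph{On the regularity of solutions of optimal transportation problems}, Acta Math. 202 (2009).

\bibitem{MTW} X.-N. Ma, N. S. Trudinger and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. 177 (2005).

\bibitem{MO} T. Miura and F. Otto, \emph{Sharp boundary $\varepsilon$-regularity of optimal transport maps}, Adv. Math. 381 (2021).

\bibitem{SY} O. Savin and H. Yu, \emph{Regularity of optimal transport between planar convex domains}, Duke Math. J. 169 (2020).

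\bibitem{TW} N. S. Trudinger and X.-J. Wang, \emph{On the second boundary value problem for Monge--Amp\`ere type equations and optimal transportation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 8 (2009).

\bibitem{V} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.

\end{thebibliography}

\end{document}
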